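# Superpolynomially many asymmetric minimal doublings of the Clifford torus

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Kapouleas and Yang [KY] constructed, for each large $m$, an embedded minimal surface of genus $m^2+1$ in the round $S^3$. It consists of two copies of the Clifford torus joined by catenoidal necks along a square lattice. Further doublings of the Clifford torus were found by Wiygul [W], Ketover–Marques–Neves [KMN], Ketover [Ke] and Kapouleas–McGrath [KM1, KM2]. All these constructions impose large symmetry groups.

For the number of congruence classes of closed embedded minimal surfaces of large genus $g$ in $S^3$, the known lower bounds are:

- $cg/\log\log g$ (Ketover [Ke]);
- $\lfloor (g-1)/4\rfloor+1$ (Karpukhin–Kusner–McGrath–Stern [KKMS1]);
- $cg^2$ (Kapouleas–McGrath [KM2]).

To my knowledge the quadratic bound is the best so far, and no closed embedded minimal surface in $S^3$ has been shown to have trivial symmetry group. In other ambient spaces, there is an exponential count of nonorientable minimal surfaces in $S^4$ [KKMS2], and a computer-assisted asymmetric free boundary example in the three-ball [PSW].

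**Theorem 1.** *There are $c>0$ and $g_0$ such that, for every $g\ge g_0$, the round $S^3$ contains at least*
$$\exp\big(c\sqrt{g\log g}\,\big)$$
*pairwise non-congruent closed embedded minimal surfaces of genus $g$ with the following properties.*

1. *Each consists of two graphs over the Clifford torus, joined by $g-1$ approximately catenoidal necks. As $g\to\infty$, their Hausdorff distance to the torus tends to $0$ and their area tends to $4\pi^2$.*
2. *For each of them, the identity is the only element of $O(4)$ preserving it.*

Section 2 proves a gluing theorem that needs no symmetry and allows a whole torus of approximately balanced neck configurations. Section 3 places the necks on about $\sqrt{g/\log g}$ parallel closed geodesics, with almost freely chosen numbers of necks on each. The main difficulty is that such configurations can be resonant. We remove all resonances by moving a few necks between two of the geodesics. Section 4 counts the surfaces and excludes symmetries.

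**Credit for ideas.** Singular Jacobi fields as models for doublings are due to Kapouleas [K]. Their analysis by averaging along circles follows [K, KM1]. Necks along torus knots were proposed by Pitts and Rubinstein and realized in [Ke, KM2]. The energy $H$ below is, up to a factor and a term accounting for the Jacobi kernel, that of Chu and Stern [CS]. Avoiding resonances through monotonicity of eigenvalues is familiar from concentration problems such as [MM]. We also use variational Lyapunov–Schmidt reduction and Ważewski's retraction argument. The proofs rely only on standard elliptic theory and topology.

**Notation.** The number of necks $n$ is always large. We write $a\lesssim b$ or $a=\tilde O(b)$ if $|a|\le n^Cb$ for a constant $C$. The symbols $O$ and $\asymp$ have their usual meaning. Auxiliary notation is local to each section.

## 2. Gluing without symmetry

Rescale the sphere to radius $\sqrt2$. Near the Clifford torus $T=\{z=0\}=\mathbb R^2/2\pi\mathbb Z^2$ the metric is
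$$(1+\sin\sqrt2z)\,d\vartheta_1^2+(1-\sin\sqrt2z)\,d\vartheta_2^2+dz^2 .$$
Horizontal translations are isometries. The area integrand of a graph is $1+\frac12|\nabla z|^2-z^2$ up to cubic terms, so the Jacobi operator is $\Delta+2$. Its kernel $\mathcal N$ is spanned by the sines and cosines of $\vartheta_1\pm\vartheta_2$, and consists of normal components of Killing fields.

Let $G\perp\mathcal N$ solve $(\Delta+2)G=2\pi(\delta_0-\Pi)$, where $\Pi$ is the projection of $\delta_0$ to $\mathcal N$. Then $G$ is even, and $G=\log r+R+O(r^2\log r)$ near $0$ for a constant $R$. For distinct points $p_i\in T$, weights $\tau_i>0$ and $e\in\mathcal N$, put
$$\varphi=\sum_i\tau_iG(\cdot-p_i)+e,$$
$$H=\frac12\sum_{i\ne j}\tau_i\tau_jG(p_i-p_j)+\frac12\sum_i\tau_i^2\Big(R+\log\frac{\tau_i}2-\frac12\Big)+\sum_i\tau_ie(p_i).$$
If $\partial_eH=0$, then $(\Delta+2)\varphi=0$ away from the $p_i$. With $r=|q-p_i|$, as $r\to0$,
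$$\varphi(q)=\tau_i\log\frac{2r}{\tau_i}+\partial_{\tau_i}H+\tau_i^{-1}\partial_{p_i}H\cdot(q-p_i)+O(r^2\log r).\tag{1}$$
Given a scale $\tau$, write $\tau_i=\tau\sigma_i$, $e=\tau\hat e$ and $\mathcal H(p,\sigma,\hat e)=\tau^{-2}H$.

**Theorem 2.** *For every $\Gamma\ge2$ there are $\Gamma'$ and $n_0$ with the following property. Let $n\ge n_0$, $\tau\in[e^{-\Gamma n},e^{-n/\Gamma}]$ and $\sigma^\circ\in[1/\Gamma,\Gamma]^n$. Let $Z\subset T^n$ be a translate of a closed connected subgroup, with tangent space $V$. Suppose that at every point $(p,\sigma^\circ,0)$ with $p\in Z$:*

- **(a)** *the $p_i$ are $1/(\Gamma n)$-separated, and $\|e\|_{L^2}\le\Gamma\max_i|e(p_i)|$ for all $e\in\mathcal N$;*
- **(b)** *$\partial_eH=0$, and $\varphi\ge\tau$ outside the discs $D(p_i,n^{-3})$;*
- **(c)** *$|\nabla\mathcal H|\le n^{-\Gamma'}$, and $|\nabla^2\mathcal H\,v|\le n^{-\Gamma'}|v|$ for $v\in V$;*
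- **(d)** *$|\nabla^2\mathcal H\,v|\ge n^{-\Gamma}|v|$ for all variations $v\perp V$ of $(p,\sigma,\hat e)$.*

*Then there are $p\in T^n$ within $n^{-3}$ of $Z$ and a closed embedded minimal surface $M$ of genus $n+1$, consisting of two graphs joined by approximately catenoidal necks at the $p_i$. Its area is $2|T|+o(1)$. In Hausdorff distance, $M$ is within $\tau^{1/2}$ of $T$, and the set $\{|A_M|\ge(\max|A_M|)^{3/4}\}$ is within $\tau^{1/2}$ of $\{p_1,\dots,p_n\}$.*

In this section, constants and the exponents in $\lesssim$ depend only on $\Gamma$. We take $\Gamma'$ large compared with them and set
$$\eta=n^{-\Gamma'/2},\qquad \delta=n^{-3},\qquad r_0=\tau^{2/3}.$$
Any fixed positive power of $\tau$ is eventually smaller than any fixed power of $1/n$. From now on $r$ is the distance to the nearest $p_i$. In an $n^{-2}$-neighbourhood of the given configurations, the derivatives of $\mathcal H$ of each fixed order are $\lesssim1$.

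### 2.1. Eliminating the weights

For $b\in\mathbb R^n$ and $e\in\mathcal N$, let $w=\sum b_iG(\cdot-p_i)+e$. Define $\mu\in\mathbb R^n$ and $\varpi\in\mathcal N^*$ by
$$w=b_i\Big(\log\frac{2r}{\tau_i}-1\Big)+\mu_i+o(1)\ \text{ at }p_i,\qquad \varpi(e')=\sum b_ie'(p_i).$$
The map $(b,e)\mapsto(\mu,\varpi)$ is the Hessian of $\mathcal H$ in the variables $(\sigma,\hat e)$.

**Lemma 3.** *At the given configurations, $|b|+|e|\lesssim|\mu|+|\varpi|$.*

*Proof.* By (a), after changing $b$ by $\tilde O(|\varpi|)$ we may assume $\varpi=0$. Then $\operatorname{div}(\varphi^2\nabla(w/\varphi))=0$ away from the $p_i$ and the zeros of $\varphi$.

On $D(p_i,2\delta)$ the gradient of $\varphi-\tau_i\log r$ is $O(n^2\tau)$, so $\varphi=\tau_i\log(2r/\tau_i)+O(\tau)$ there. With (b), this gives $\varphi\ge\tau$ on $\{r\ge r_0\}$.

Put $l_i=\log(2r_0/\tau_i)\asymp n$. Integration by parts, (1) and (c) give
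$$0\le\int_{r\ge r_0}\varphi^2\Big|\nabla\frac w\varphi\Big|^2=-2\pi\sum_i\frac{(b_i(l_i-1)+\mu_i)(b_i-\mu_i)}{l_i}+\tilde O(\eta^2)(|b|+|e|)^2 .$$
Thus $|b|\lesssim|\mu|+\eta(|b|+|e|)$. Also $|e|\lesssim|b|+|\mu|$ by (a). For large $\Gamma'$ the term containing $\eta$ is absorbed. ∎

Consider the configurations $p=p^\circ+\xi$ with $p^\circ\in Z$, $\xi\in V^\perp\subset\mathbb R^{2n}$ and $|\xi|<2\eta$. By Lemma 3 and the contraction principle, the equations $\partial_\sigma\mathcal H=\partial_{\hat e}\mathcal H=0$ have a locally unique solution
$$(\sigma(p),\hat e(p))=(\sigma^\circ,0)+\tilde O(|\xi|+\eta^2).$$
It is smooth in $p$, with derivatives $\lesssim1$. We use these values from now on. Lemma 3 persists by perturbation, and as in its proof $\varphi\ge\tau/2$ on $\{r\ge r_0\}$.

Let $h(p)=\mathcal H(p,\sigma(p),\hat e(p))$, and let $\mathsf A(p^\circ)$ be the compression of $\nabla^2h(p^\circ)$ to $V^\perp$. By (c) and (d), the compression of $\nabla^2\mathcal H$ to the full orthogonal complement of $V$ has inverse of norm $\lesssim1$. The Schur complement formula identifies $\mathsf A^{-1}$ with a block of that inverse. Using (c) again,
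$$\nabla h(p^\circ+\xi)=\mathsf A(p^\circ)\xi+\tilde O(\eta^2),\qquad \|\mathsf A\|+\|\mathsf A^{-1}\|+\|\nabla \mathsf A\|\lesssim1.\tag{2}$$

### 2.2. The initial surfaces

Let $a_i=\tau_i/2$. Glue two copies, labelled $\pm$, of $T\setminus\bigcup D(p_i,a_i)$ along their boundaries. This gives a surface $S$ of genus $n+1$. Near the $i$-th circle use the coordinates $(t,\theta)$, where $\theta$ is the polar angle, $r=a_ie^{|t|}$, and the sign of $t$ is that of the sheet.

Fix a cutoff $\zeta$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\zeta_i=\zeta(|q-p_i|/\delta)$ and $\zeta_0=1-\sum_{i\ge1}\zeta_i$. With $\mathbf n=(\cos\theta,\sin\theta)$, define in the coordinates $(q,z)$
$$X=\zeta(r/r_0)\,(p_i+\tau_i\cosh t\;\mathbf n,\ \tau_it)+(1-\zeta(r/r_0))\,(q,\pm\varphi(q)),$$
$$N=\zeta(r/r_0)\,(-\operatorname{sech}t\;\mathbf n,\ \tanh t)+(1-\zeta(r/r_0))\,(0,\pm1).$$

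Let $\rho=(1-\zeta_0)r+\zeta_0\delta$ and $\chi=\rho^{-2}|dq|^2$. The metric $\chi$ equals $dt^2+d\theta^2$ on $\{r\le\delta\}$. It has uniformly bounded geometry and area $\lesssim1$. Write $\|\cdot\|_k$ for the $C^{k,1/2}(S,\chi)$ norm. Define $F(u)$ and $\mathcal L$ by
$$\frac d{ds}\Big|_{0}\operatorname{Area}(X+(u+sv)N)=-\int F(u)\,v\,d\chi,\qquad \mathcal L=\Delta_\chi+2\rho^2+2(1-\zeta_0)\operatorname{sech}^2t .$$
For small $u$, $F(u)$ is the mean curvature of $X+uN$ times a nowhere vanishing function.

**Lemma 4.** *We have $\|F(0)\|_0\lesssim\tau^{4/3}$. In operator norm, $\|F'(0)-\mathcal L\|\lesssim\tau^{1/3}$, and $\|F'(u)-F'(0)\|\lesssim\|u\|_2/\tau$ whenever $\|u\|_2\le\tau^{7/6}$.*

*Proof.* Work on a unit $\chi$-ball whose centre has $\rho=\rho_*\ge\tau/(2\Gamma)$. Translate horizontally and dilate by $1/\rho_*$. Then $F(u)/\rho_*$ is a fixed smooth function of the jets of $u/\rho_*$ and of the rescaled data. These data are uniformly bounded and nondegenerate, as the following comparisons show. This gives the last estimate.

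If the ball meets $\{r<2r_0\}$, it lies in $\{r\le20r_0\}$. We have $\tau_i\cosh t=r+a_i^2/r$, and (1) gives $\varphi=\tau_i|t|+\tilde O(\tau r)$, with scale-invariant derivative bounds. So the rescaled immersion and ambient metric are $\tilde O(\tau^{2/3})$-close to a catenoid and the Euclidean metric. The field $N$ is $\tilde O(\tau^{1/3})$-close to the catenoid's normal. Hence $F(0)\lesssim\rho_*\tau^{2/3}$, and $F'(0)$ is $\tilde O(\tau^{1/3})$-close to $\Delta_\chi+2\operatorname{sech}^2t$. The term $2\rho^2$ is $O(\tau^{4/3})$.

Otherwise the rescaled immersion is the graph, over the minimal surface $z=0$, of a Jacobi field of size $\tilde O(\tau/\rho_*)$. Hence $F(0)\lesssim\tau^2/\rho_*\lesssim\tau^{4/3}$, and $F'(0)$ is $\tilde O(\tau^{1/3})$-close to $\rho^2(\Delta+2)$. Here $\operatorname{sech}^2t=O(\tau^{2/3})$. ∎

### 2.3. Solving modulo a finite-dimensional space

Let $\{w_\alpha\}$ consist of the following $2n+4$ functions:

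- on each neck, the two components of $\zeta(|t|)\operatorname{sech}t\;\mathbf n$;
- the functions $\pm\rho^2\zeta_0e$, with the sign of the sheet, for $e$ in an orthonormal basis of $\mathcal N$.

**Lemma 5.** *If $\int uw_\alpha\,d\chi=0$ for all $\alpha$, and $f=\mathcal Lu-\sum\lambda_\alpha w_\alpha$, then $\|u\|_2+|\lambda|\lesssim\|f\|_0$.*

*Proof.* Put $\epsilon=\|f\|_0+\tau^{1/3}\|u\|_2$. It suffices to prove $\|u\|_2+|\lambda|\lesssim\epsilon$.

*The multipliers.* Let $J_\alpha$ be the components of $\zeta(r/r_0)\operatorname{sech}t\;\mathbf n$ on each neck, together with the four functions
$$\zeta(r/r_0)\,e(p_i)\tanh t\pm(1-\zeta(r/r_0))\,e .$$
Then $\mathcal LJ_\alpha=\tilde O(\tau^{1/3})$. The matrix $\int J_\alpha w_\beta\,d\chi$ is block diagonal with bounded inverse. Testing the equation against the $J_\alpha$ gives $|\lambda|\lesssim\epsilon$, and so $\|\mathcal Lu\|_0\lesssim\epsilon$.

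*The necks.* On the cylinder $\{r\le\tau^{1/3}\}=\{|t|\le t_i\}$ we have
$$(\partial_t^2+\partial_\theta^2+2\operatorname{sech}^2t)u=\tilde O(\epsilon).$$
On its part $\{r\le10r_0\}$ we have $\cosh t/\cosh t_i\lesssim\tau^{1/3}$. Decompose $u$ into Fourier modes in $\theta$.

- The $L^2(d\theta)$ norm $y(t)$ of the modes of order at least two satisfies $y''\ge2y-\tilde O(\epsilon)$ where $y>0$. The maximum principle gives $y\lesssim\epsilon+\|u\|_2\cosh t/\cosh t_i$.
- For a coefficient $u_1$ of order one, $v=u_1'+u_1\tanh t$ satisfies $v'-v\tanh t=\tilde O(\epsilon)$. Integrating from the nearer end bounds $v$ in the same way as $y$. Thus $u_1=u_1(0)\operatorname{sech}t+\tilde O(\epsilon)$ on $\{r\le10r_0\}$. Orthogonality gives $u_1(0)\lesssim\epsilon$.
- For order zero, use variation of constants with the solutions $\tanh t$ and $t\tanh t-1$, noting that $t_i=O(n)$.

Interior estimates now give numbers $c_i,b_i\lesssim\|u\|_2$ such that, in $C^2(\chi)$,
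$$u=c_i\tanh t+b_i(t\tanh t-1)+\tilde O(\epsilon)\quad\text{on }\{r\le3r_0\}.\tag{3}$$

*The sheets.* Let $u^\pm$ be the restrictions of $u$ to the sheets. With $\zeta=\zeta(r/r_0)$, define on $T$
$$u_{\rm o}=(1-\zeta)\frac{u^+-u^-}2+\zeta c_i,\qquad u_{\rm e}=(1-\zeta)\frac{u^++u^-}2+\zeta b_i\Big(\log\frac r{a_i}-1\Big).$$
By (3), $(\Delta+2)u_{\rm o}=f_{\rm o}$ and $(\Delta+2)u_{\rm e}=2\pi\sum b_i\delta_{p_i}+f_{\rm e}$, where
$$|f_{\rm o}|+|f_{\rm e}|\lesssim\epsilon\,|\log\rho|\max(\rho,r_0)^{-2}.$$
The $L^1$ norms of these errors, and the suprema of their convolutions with $G$, are $\lesssim\epsilon$.

Hence $u_{\rm o}$ is within $\tilde O(\epsilon)$ of $\mathcal N$. The last four orthogonality conditions then give $u_{\rm o}\lesssim\epsilon$. Similarly, $u_{\rm e}=\sum b_iG(\cdot-p_i)+e+\tilde O(\epsilon)$ for some $e\in\mathcal N$. Comparing the expansions at $p_i$ gives $\mu\lesssim\epsilon$, and testing against $\mathcal N$ gives $\varpi\lesssim\epsilon$. By Lemma 3, $|b|+|e|\lesssim\epsilon$.

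Thus $\sup|u|\lesssim\epsilon$, and Schauder estimates finish the proof. ∎

The map $(u,\lambda)\mapsto f$ in Lemma 5 has Fredholm index zero, so it is invertible. By Lemma 4 and the contraction principle, the system
$$F(u)=\sum\lambda_\alpha w_\alpha,\qquad\int uw_\alpha\,d\chi=0\tag{4}$$
has a unique solution with $\|u\|_2+|\lambda|\le\tau^{7/6}$. It is smooth and satisfies $\|u\|_2+|\lambda|\lesssim\tau^{4/3}$. Let $M_p$ be the image of $X+uN$.

The surface $M_p$ is embedded. Each piece $|t|\le2$ is, after scaling, a $C^2$-small perturbation of a catenoid. On the part of either sheet with $|t|\ge1$ and $r\le3r_0$, the horizontal projection is $C^1$-close in log-polar coordinates to $(\log(\tau_i\cosh t),\theta)$. For $r\ge2r_0$ it is the identity. So away from the pieces $|t|<1$ the sheets are graphs. Their heights have opposite signs, because $\varphi\ge\tau/2$ on $\{r\ge r_0\}$ and $u=o(\tau)$.

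Moreover $|A_{M_p}|\le C/\rho$ everywhere, and $|A_{M_p}|\asymp1/\tau$ on each waist. Thus $M_p$ has all the properties in Theorem 2, except possibly minimality.

### 2.4. The reduced area

Put $W(p)=\operatorname{Area}(M_p)$. Identify the surfaces $S$ for nearby configurations $p,p'$ as follows:

- preserve $(t,\theta)$ where $|t|\le2$;
- preserve $(r,\theta)$ where $|t|\ge4$ and $r\le\delta$, interpolating in $t$ in between;
- elsewhere use $q\mapsto q+\sum\zeta_i(q)(p_i'-p_i)$.

All data then depend smoothly on $p$. By the implicit function theorem, so do $u$ and $W$.

Move $p_i$ with unit velocity $v$. Then $\dot X=\zeta_iv+\tilde O(\tau)$, and the derivatives of $N$ and of $w_\alpha d\chi$ are $\lesssim1$. Differentiating the constraints in (4) gives $\int\dot uw_\alpha\,d\chi\lesssim\tau^{4/3}$. If $\nu$ is the unit normal of $M_p$, the first variation of area along a field $\mathcal Y$ is
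$$\delta A(\mathcal Y)=-\sum_\alpha\lambda_\alpha\int w_\alpha\frac{\langle \mathcal Y,\nu\rangle}{\langle N,\nu\rangle}\,d\chi.\tag{5}$$
Therefore
$$\partial_{p_i}W\cdot v=\delta A(\zeta_iv)+\tilde O(\tau|\lambda|).\tag{6}$$

**Critical points of $W$ give minimal surfaces.** Let $\lambda_i\in\mathbb R^2$ be the multipliers of the $i$-th neck, and let $e_\lambda\in\mathcal N$ represent the other four. By (5) and (6),
$$\partial_{p_i}W=c_0\lambda_i+\tilde O(\tau^{1/3}|\lambda|)$$
for a fixed $c_0>0$. At a critical point, then, $\lambda_i\lesssim\tau^{1/3}|\lambda|$. Apply (5) to a Killing field whose normal component along $T$ is a unit vector $e\in\mathcal N$. This gives
$$0=-2\int_T\zeta_0\,e\,e_\lambda+\tilde O(\tau^{1/3}|\lambda|).$$
Hence $|\lambda|\lesssim\tau^{1/3}|\lambda|$, so $\lambda=0$.

**The gradient of $W$.** The field $\zeta_iv$ is Killing except over the annulus $\delta\le|q-p_i|\le2\delta$. There $M_p$ consists of the graphs of $\pm(\varphi+u^\pm)$. The expansion of the area integrand gives
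$$\delta A(\zeta_iv)=2\int\Theta(v,\nabla\zeta_i)+\tilde O(\tau^{7/3}),\qquad \Theta=\big(\tfrac12|\nabla\varphi|^2-\varphi^2\big)I-d\varphi\otimes d\varphi .$$
The tensor $\Theta$ is divergence free away from the $p_j$. By (1),
$$\int\Theta(v,\nabla\zeta_i)=-\lim_{s\to0}\oint_{\partial D(p_i,s)}\Theta(v,\mathbf n)=2\pi\,\partial_{p_i}H\cdot v .$$
Since $\partial_pH=\tau^2\nabla h$, equations (2) and (6) give
$$(4\pi\tau^2)^{-1}\nabla W=\mathsf A(p^\circ)\xi+\tilde O(\eta^2).\tag{7}$$

**Existence of a critical point.** Let $P_\pm(p^\circ)$ be the positive and negative spectral projections of $\mathsf A(p^\circ)$. Their derivatives are $\lesssim1$ by (2). Set
$$\mathcal B=\{(p^\circ,\xi):|P_+\xi|\le\eta,\ |P_-\xi|\le\eta\},\qquad\mathcal B^-=\mathcal B\cap\{|P_-\xi|=\eta\}.$$
Along the flow of minus the field (7),
$$\tfrac12\big(|P_\pm\xi|^2\big)'=-\langle \mathsf AP_\pm\xi,P_\pm\xi\rangle+\tilde O(\eta^3).$$
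For large $\Gamma'$, the flow therefore crosses $|P_+\xi|=\eta$ strictly inwards and $|P_-\xi|=\eta$ strictly outwards.

Suppose $W$ had no critical point in the compact set $\mathcal B$. Then every orbit would leave through $\mathcal B^-$, with continuous exit time, so $\mathcal B$ would deformation retract onto $\mathcal B^-$. But $(\mathcal B,\mathcal B^-)$ is homotopy equivalent to the disc and sphere bundle pair of $\operatorname{im}P_-\to Z$. Its mod 2 cohomology is nonzero by the Thom isomorphism. This contradiction proves Theorem 2. ∎

## 3. Many admissible configurations

### 3.1. Rows

Use orthonormal coordinates $x,y$ on $T$ in the directions $(2,-1)$ and $(1,2)$. With $Y=2\pi\sqrt5$, the period lattice is generated by $(0,Y)$ and $(Y/5,3Y/5)$. A *row* is a set of equally spaced points on a closed geodesic $x=\text{const}$.

Let $B$ be a large constant, and put
$$k_*=\sqrt{n\log n},\qquad m=\lceil Bk_*\rceil,\qquad K=\lfloor n/(8m)\rfloor .$$
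We use $K$ rows, numbered $0,\dots,K-1$ in cyclic order. Row $j$ has $N_j$ points, where
$$N_1=m,\qquad N_3=m+1,\qquad N_4,\dots,N_{K-1}\in[m,2m]\ \text{ are arbitrary integers},$$
$$N_2=\lfloor n/4\rfloor-t,\qquad N_0=n-\sum_{j\ne0}N_j\ge n/2,\qquad t\in\{0,\dots,5K\}.$$
Call rows $0$ and $2$ *heavy* and the others *light*. Put $m_j=N_j/\sqrt5$, so that the spacing in row $j$ is $2\pi/m_j$.

Given the positions $x_j$ of the rows, let $Z$ be the torus of configurations obtained by translating the whole configuration and by sliding the rows independently in $y$.

**Proposition 6.** *There is an absolute constant $\Gamma$ such that, for every $\Gamma'$, the following holds if $B$ and then $n$ are large enough. For every choice of $N_4,\dots,N_{K-1}$, there are $t$, positions $x_j$ and weights satisfying the hypotheses of Theorem 2.*

In this section, constants and the exponents in $\lesssim$ are absolute. In particular they do not depend on $B$. The symbol $o(1)$ refers to $n\to\infty$ with $B$ fixed. Note that $n/m^2=o(1)$.

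### 3.2. Fourier expansion

Functions on $T$ decompose into modes $\psi(x)e^{iky}$, where $k\in\mathbb Z/\sqrt5$ and
$$\psi(x+Y/5)=e^{-3ikY/5}\psi(x).\tag{8}$$
The factor in (8) depends only on the class of $k$ modulo $\sqrt5$, and there are five classes. The kernel $\mathcal N$ involves only $|k|\in\{1/\sqrt5,3/\sqrt5\}$.

Write $G=\frac{2\pi}Y\sum_\kappa g_\kappa(x)e^{i\kappa y}$ and $\omega_\kappa^2=\kappa^2-2$. For $|\kappa|\ge2$, the function $g_\kappa$ is the sum of $-e^{-\omega_\kappa|x|}/(2\omega_\kappa)$ and its periodic images under (8).

To differentiate these series on a row, put $G_\epsilon(x,y)=\frac12(G(x+\epsilon,y)+G(x-\epsilon,y))$. As $\epsilon\to0$, the function
$$\frac12\sum_{i,i'}\tau_i\tau_{i'}G_\epsilon(p_i-p_{i'})+\frac12\sum_i\tau_i^2\Big(\log\frac{\tau_i}{2\epsilon}-\frac12\Big)+\sum_i\tau_ie(p_i),\tag{9}$$
with the diagonal terms included, converges to $H$ locally in $C^2$.

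Our rows will be at least $cm/n$ apart. In the gradient and Hessian of (9), discard the terms with $|\kappa|>k_*$ that come from different rows or from periodic images. We call the resulting limits the *truncated* gradient and Hessian. Since $k_*m/n\ge B\log n$,
$$\text{truncation changes }\nabla\mathcal H\text{ and }\nabla^2\mathcal H\text{ by }\tilde O(n^{-cB}).\tag{10}$$

Let $\gamma_\kappa=-e^{-\omega_\kappa\epsilon}/(2\omega_\kappa)$. For row $j$ and $|k|\le m_j/2$, let $\sum_k'$ denote summation over $\kappa\in k+m_j\mathbb Z$, $\kappa\ne k$. Define the following limits as $\epsilon\to0$:
$$S_0(k)=\lim\Big(m_j{\sum_k}'\gamma_\kappa-\log\epsilon\Big),\quad S_1=\lim m_j{\sum_k}'\kappa\gamma_\kappa,\quad S_2=\lim m_j\Big({\sum_k}'-{\sum_0}'\Big)\kappa^2\gamma_\kappa .$$
They depend on $j$ through $m_j$. With $s_0=S_0(k)-S_0(0)$, they satisfy
$$\begin{aligned}S_0(0)&=\log m_j+O(m_j^{-2}),& s_0&=O(k^2m_j^{-2}),\\ S_1&=k\,(1+O(m_j^{-2})),& S_2&=\tfrac12k^2(1+O(m_j^{-2})).\end{aligned}\tag{11}$$

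Indeed, if $\omega_\kappa$ is replaced by $|\kappa|$, the expressions for $S_0(0)$, $S_1$, $S_2$ become
$$\log\frac{1-e^{-m_j\epsilon}}\epsilon,\qquad \frac{m_j\sinh k\epsilon}{e^{m_j\epsilon}-1},\qquad m_j\,\partial_\epsilon\frac{\cosh k\epsilon-1}{e^{m_j\epsilon}-1}.$$
These tend to $\log m_j$, $k$ and $k^2/2$. The replacement changes $\gamma_\kappa$ by an even function whose $l$-th derivative is $O(|\kappa|^{-3-l})$, uniformly in $\epsilon$. Pairing $\kappa=k\pm\nu m_j$ for $\nu\ge1$, Taylor's formula and dominated convergence give the stated errors. The bound on $s_0$ follows in the same way from $\partial_\kappa^2\gamma_\kappa=O(|\kappa|^{-3})$.

### 3.3. Balancing

For a parameter $\Lambda\asymp n$, define $L_j=\Lambda+O(\log n)$, $\tau_j$ and $\ell_j\in(0,\pi/\sqrt8)$ by
$$L_j=\log\frac2{\tau_j}-S_0(0),\qquad \tau_j\sqrt{L_j^2+m_j^2/8}=2e^{-\Lambda},\qquad \sqrt2\cot(\sqrt2\ell_j)=\frac{4L_j}{m_j}.\tag{12}$$
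The first two equations amount to $L_j-\frac12\log(L_j^2+m_j^2/8)=\Lambda-S_0(0)$. This determines $L_j$, and $\partial_\Lambda L_j=1+O(1/n)$.

The light rows contain at least $n/9$ points. So $\sum2\ell_j$ is large when $\Lambda/n$ is a small constant, and small when $\Lambda/n$ is a large constant. In between, its derivative is $\asymp-1/n$. Fix the value $\Lambda\asymp n$ for which
$$\sum_j2\ell_j=Y/5.$$
Then $\ell_j\asymp m/n$ for light rows. For heavy rows, $\sqrt2\ell_j$ stays in a compact subset of $(0,\pi/2)$. All the $\tau_j$ are comparable to $\tau:=e^{-\Lambda}/n$.

We need the dependence of $\Lambda$ on $t$. At fixed $\Lambda$, adding a point to a heavy row changes $L_j$ by $O(1/n)$. It therefore increases $\ell_j$ by
$$\frac1{4\sqrt5\,L_j\,(1+m_j^2/(8L_j^2))}+O(n^{-2}).$$
Since $N_2\le n/4$ and $N_0\ge n/2$, moving a point from row $2$ to row $0$ decreases $\sum\ell_j$ by an amount $\asymp1/n$. Consequently
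$$c\le\Lambda(t)-\Lambda(t+1)\le C.\tag{13}$$

Divide the $x$-circle into consecutive *cells* of lengths $2\ell_j$. Put row $j$ at the centre $x_j$ of its cell, give its points the weight $\tau_j$, and take $e=0$. On cell $j$ define
$$\varphi_0(x)=2e^{-\Lambda}\cos\big(\sqrt2(\ell_j-|x-x_j|)\big).$$
This is $C^1$ across the ends of the cells. By (12), $\varphi_0(x_j)=\tau_jL_j$ and $\varphi_0'(x_j\pm)=\pm m_j\tau_j/2$. Thus $\varphi_0''+2\varphi_0=\sum m_j\tau_j\delta_{x_j}$, and $\varphi_0$ is the $y$-average of $\varphi$.

The truncated gradient vanishes on all of $Z$:

- the weight derivative is $\varphi_0(x_j)+\tau_j(S_0(0)+\log(\tau_j/2))=0$;
- the $x$-derivative is a multiple of $\varphi_0'(x_j+)+\varphi_0'(x_j-)=0$;
- the $y$-derivative is a sum that is odd in $\kappa$;
- $\partial_eH=0$ exactly, since row $j$ carries only frequencies in $m_j\mathbb Z$.

Condition (a) holds because the spacings are at least $c/n$, and rows $3,\dots,K-1$ are $o(1)$-dense in a strip of width at least $c$.

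For (b), let $(x_j,y_j)$ be a point of row $j$, with the lift chosen so that $|x-x_j|$ is least. The nonzero modes of this row contribute
$$\tau_j\log\big|1-e^{m_j(-|x-x_j|+i(y-y_j))}\big|+O(\tau m^{-2})$$
to $\varphi$. So $\varphi-\varphi_0=O(\tau\log n)$ outside the discs of radius $n^{-3}$. Since $\varphi_0\ge cn\tau$, condition (b) follows.

### 3.4. The Hessian

By (10), Proposition 6 now follows from the next claim.

**Claim.** *The truncated Hessian annihilates $V$. For a suitable $t$, at every point of $Z$, a variation whose image has norm $\varrho$ lies within $\tilde O(\varrho)$ of $V$.*

We use the variables $\delta\tau_i$, $\tau_i\delta p_i$ and $\delta e$ for $H$. Up to the common factor $\tau$, they differ from the variables of $\mathcal H$ by bounded factors. Complexify, and expand the variation on row $j$ in the modes
$$\delta\tau=b_je^{iky},\qquad \tau_j\,\delta p=(f_j,\ ia_j)\,e^{iky},\qquad -m_j/2<k\le m_j/2 .$$
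Write $\delta e=\sum e_k(x)e^{iky}$ and $\beta_j=b_j+ka_j$. The truncated Hessian does not couple different values of $k$.

Let $[\cdot]_j$ and $\langle\cdot\rangle_j$ denote the jump and the mean of the one-sided limits at $x_j$. Differentiating (9), the components of the image corresponding to $b_j$, $a_j$, $f_j$ are
$$\begin{aligned}&\langle\psi\rangle_j-(L_j-1-s_0)b_j+S_1a_j,\\ &k\langle\psi\rangle_j+S_1b_j+S_2a_j,\\ &\langle\psi'\rangle_j-(2L_j+S_2-2s_0)f_j .\end{aligned}\tag{14}$$
The term $2L_j$ comes from $\varphi_0''(x_j\pm)=-2\tau_jL_j$. The function $\psi$ collects the terms with $\kappa=k$.

For $|k|\le k_*$ it is
$$\psi=\sum_jm_j\big(\beta_jg_k(x-x_j)-f_jg_k'(x-x_j)\big)+e_k,$$
so that
$$[\psi']_j=m_j\beta_j,\qquad[\psi]_j=-m_jf_j.\tag{15}$$
The $\mathcal N$-component of the image is, up to a constant factor, the projection to $\mathcal N$ of the sources of these functions. Hence $\psi''-\omega_k^2\psi=\tilde O(\varrho)$ between the rows.

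For $|k|>k_*$ the rows decouple, and
$$\langle\psi\rangle_j=-\frac{m_j\beta_j}{2\omega_k},\qquad \langle\psi'\rangle_j=\frac{m_j\omega_kf_j}2.$$
None of these equations depends on the point of $Z$. By conjugation we may assume $k\ge0$.

**The modes $k>k_*$.** By (11), the coefficient of $f_j$ in (14) is at least $m_jk/5-Cn\ge1$. The matrix acting on $(b_j,a_j)$ has diagonal entries at most $-cn$ and $-m_jk/5$, and off-diagonal entries $O(m_j)$. Its determinant is at least $cnm_jk_*-Cm_j^2\ge1$. So these modes are $\tilde O(\varrho)$.

**The mode $k=0$.** The $a_j$ do not occur in (14); they are the slidings of the rows. On cell $j$, recentred at $0$, the homogeneous equations have a two-dimensional solution space.

The odd solution is $e^\Lambda\varphi_0'$. It vanishes at both ends of the cell and has derivative $-4$ there. The even solution is proportional to
$$\cos\sqrt2x+\frac{m_j}{\sqrt8(L_j-1)}\sin\sqrt2|x| .$$
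By (12), this has derivative $\frac{m_j}2\cos(\sqrt2\ell_j)\big(\frac1{L_j-1}-\frac1{L_j}\big)$ at $\ell_j$. Let $\psi_j$ be its multiple with end values $1$. Then $\psi_j'(\ell_j)\ge cn^{-2}$.

On cell $j$ we can write $\psi=u_j\psi_j+v_je^\Lambda\varphi_0'+\tilde O(\varrho)$, with the same bound for the derivative of the error. Continuity of $\psi$ at the ends gives $u_j-u_{j+1}\lesssim\varrho$. Summing the continuity conditions for $\psi'$ gives $\sum u_j\psi_j'(\ell_j)\lesssim\varrho$. Hence $u_j\lesssim\varrho$, and then $v_j-v_{j+1}\lesssim\varrho$.

So $\psi$ is within $\tilde O(\varrho)$ of a multiple of $\varphi_0'$. By (15), the exact solution $\varphi_0'$ corresponds to $b_j=0$, $f_j=-\tau_j$, which is a common translation in $x$. This proves the Claim for $k=0$, and shows that $V$ is annihilated.

**The modes $0<k\le k_*$.** Substitute $a_j=(\beta_j-b_j)/k$ in the first two lines of (14). By (11), they give $b_j=O(1/n)\beta_j+\tilde O(\varrho)$. The remaining equations become
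$$\langle\psi\rangle_j=-\tfrac12\upsilon_j[\psi']_j+\tilde O(\varrho),\qquad\langle\psi'\rangle_j=-\tfrac12\alpha_j[\psi]_j+\tilde O(\varrho),$$
with real coefficients
$$\upsilon_j=\frac{1+O(1/n)}{m_j},\qquad \alpha_j=\frac{4L_j}{m_j}+\frac{k^2(1+O(1/n))}{m_j}.\tag{16}$$

Drop the index $j$, write $\omega=\omega_k$, and put $D=\omega\coth\omega\ell$ and $P=\omega^2/\sinh^2\omega\ell$. The even and odd homogeneous solutions on the cell have the following values of $\psi'/\psi$ at its right end:
$$E^+=D+\frac{\upsilon P}{1-\upsilon D},\qquad E^-=D-\frac P{D-\alpha}.\tag{17}$$

We check the denominators. The function $d(w)=\sqrt w\coth\sqrt w$ is analytic for $w>-\pi^2$, and $d'(w)\asymp(1+|w|)^{-1/2}$ for $w\ge-\pi^2/4$. With $s=k\ell$, we have $\ell D=d(s^2-2\ell^2)$, while (12) gives $4L_j\ell/m_j=d(-2\ell^2)$. Also $(k+1/\ell)/m_j\le C/B$. For large $B$ it follows that
$$1-\upsilon D\ge\tfrac12,\qquad D-\alpha\ge\frac{ck^2\ell}{1+k\ell}.\tag{18}$$
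So the Dirichlet problem on each cell is uniquely solvable, with polynomial bounds.

Let $u_j$ be the value of $\psi$ at the right end of cell $j$, and define $u_{-1}$ from $u_{K-1}$ by (8). Continuity of $\psi'$ at the ends reads $Q_ku=\tilde O(\varrho)$. Here $Q_k$ is the Hermitian $K\times K$ matrix of the form
$$\frac12\sum_j\Big(E_j^+|u_j+u_{j-1}|^2+E_j^-|u_j-u_{j-1}|^2\Big).$$
If $\|Q_k^{-1}\|\lesssim1$, then $u$, $\psi$ and $\psi'$ are $\tilde O(\varrho)$. By (15), so are $\beta_j$ and $f_j$, and then $b_j$, $a_j$ and $e_k$. The following lemma therefore completes the proof of the Claim and of Proposition 6.

### 3.5. Removing the resonances

**Lemma 7.** *There is $t\in\{0,\dots,5K\}$ such that $\|Q_k^{-1}\|\lesssim1$ for all $0<k\le k_*$.*

*Proof.* By (17) and (18), $E^\pm\ge1$ once $s$ exceeds an absolute constant. So $Q_k\ge I$ for $k>k_1:=C_1n/m$, with $C_1$ a large absolute constant.

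Fix one of the five classes modulo $\sqrt5$, so that the factor in (8) is fixed. Order lexicographically the pairs $(k,t)$ with $0<k\le k_1$ in this class. There are two kinds of step:
$$\text{(I)}\ \ (k,t)\to(k,t+1),\qquad\text{(II)}\ \ (k,5K)\to(k+\sqrt5,0).$$
We show that the matrix $k\Lambda^{-2}Q_k$ increases by at least $n^{-3}I$ at every step. Put $\tilde E^\pm=k\Lambda^{-2}E^\pm$.

*Light cells.* Here $s\asymp km/n$ is bounded, while $\ell$ and $h:=1/(m_j\ell)$ are $o(1)$. First omit the $O(1/n)$ terms in (16). Put
$$w=s^2-2\ell^2,\qquad \tilde d=\frac w{\sinh^2\sqrt w},\qquad d_1=\frac{d(w)-d(-2\ell^2)}{s^2}.$$
Then $\tilde E^+=(\Lambda\ell)^{-2}sU^+$ and $\tilde E^-=(\Lambda\ell)^{-2}U^-/s$, where
$$U^+=d(w)+\frac{h\tilde d}{1-h\,d(w)},\qquad U^-=s^2d(w)-\frac{\tilde d}{d_1-h}.$$
Both are smooth functions of $(s,\ell^2,h)$ for bounded $s\ge0$ and small $(\ell^2,h)$, including at $s=0$. At $\ell^2=h=0$,
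$$sU^+=s^2\coth s,\qquad \frac{U^-}s=s^2\coth s-\frac1{\sinh s}\cdot\frac{s^3}{s\cosh s-\sinh s}.$$
Both have positive derivative for $s>0$, because $(s\cosh s-\sinh s)/s^3$ has nonnegative Taylor coefficients. Near $s=0$ they behave like $s$ and $-3/s$. On bounded intervals their derivatives are therefore $\asymp1$ and $\asymp s^{-2}$.

Now regard $k$ and $\Lambda$ as real variables, with $m_j$ fixed and $\ell$ given by (12). Let $\mathcal D$ be either $k\partial_k$ or $-\Lambda\partial_\Lambda$. Then $\mathcal D\log s=1+o(1)$, while $\mathcal D\log(\Lambda\ell)$, $\mathcal D\ell^2$ and $\mathcal Dh$ are $o(1)$. Since $\Lambda\ell\asymp m$,
$$c\,s^{\pm1}m^{-2}\le\mathcal D\tilde E^\pm\le C\,s^{\pm1}m^{-2}.\tag{19}$$
The omitted terms of (16) change $U^\pm$ by $O(h/n)$. They thus change $\tilde E^\pm$ by only $o(1/n)\,s^{\pm1}m^{-2}$.

In step (I), $\log\Lambda$ decreases by an amount $\asymp1/n$, by (13). So both $\tilde E^\pm$ increase by at least $cs/(nm^2)\ge c'k/(mn^2)$.

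In step (II), $k$ is multiplied by at most $6$, and $\log k$ increases by at least $c/k\ge c'm/n$. Meanwhile $\log\Lambda$ increases by $O(K/n)=O(1/m)=o(m/n)$. By (19), both $\tilde E^\pm$ increase by at least $c/(mn)$.

*Heavy cells.* Here $m_j\asymp n$ and $\ell\asymp1$. Up to $O(1/n)$, the numbers $E^\pm$ are given by (17) with $\upsilon=0$ and $\alpha=\sqrt2\cot\sqrt2\ell$. These two functions of $(k,\ell)$ equal $k+O(1/k)$, and their $\ell$-derivatives are bounded uniformly in $k$.

In step (I), $\ell$ changes by $O(1/n)$, and hence so do $E^\pm$. Also $\Lambda^{-2}$ increases by $O(n^{-3})$, and $E^\pm\ge-C$. So $\tilde E^\pm$ decrease by at most $Ck/n^3$.

In step (II), $k/\Lambda$ increases and $\tilde E^\pm=(k/\Lambda)^2+O(n^{-2})$. So $\tilde E^\pm$ decrease by at most $C/n^2$.

*Conclusion.* In both steps, the possible loss in a heavy cell is $O(m/n)=o(1)$ times the gain in a light cell. The heavy cells are not adjacent, so every end of a cell belongs to a light cell. Hence $k\Lambda^{-2}Q_k$ increases by at least $c\,m^{-1}n^{-2}I\ge n^{-3}I$ at every step.

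By the min-max principle, each of its $K$ ordered eigenvalues lies in $(-\frac12n^{-3},\frac12n^{-3})$ for at most one pair $(k,t)$ of the class. The five classes thus exclude at most $5K$ values of $t$. There are $5K+1$ values, so one remains. ∎

## 4. Proof of Theorem 1

Take $\Gamma$ from Proposition 6, then $\Gamma'$ from Theorem 2, and then fix $B$. Let $n=g-1$ be large. For each sequence $(N_4,\dots,N_{K-1})$ we obtain an embedded minimal surface of genus $g$. After rescaling to the unit sphere, it has property 1. The number of sequences is
$$(m+1)^{K-4}\ge\exp\big(c\sqrt{g\log g}\,\big).$$

Let $M$ and $M'$ be two of these surfaces, and suppose $\mathcal RM=M'$ with $\mathcal R\in O(4)$. We show that the sequences agree and that $\mathcal R$ is the identity.

**Reduction to an isometry of $T$.** By Theorem 2, $\mathcal RT$ is within $O(e^{-cn})$ of $T$. The quadratic forms on $\mathbb R^4=\mathbb C^2$ vanishing on $T$ are the multiples of $\mathfrak q=|z_1|^2-|z_2|^2$. Hence $\mathfrak q\circ\mathcal R=\pm\mathfrak q+O(e^{-cn})$. So $\mathcal R$ is within $O(e^{-cn})$ of some $\mathcal R_0\in O(4)$ that preserves or exchanges the two coordinate planes. Such an $\mathcal R_0$ preserves $T$.

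**The rows are preserved.** The map $\mathcal R$ matches the high-curvature sets of Theorem 2. So $\mathcal R_0$ maps the row configuration of $M$ to that of $M'$ up to $O(n^{-3})$. As the points are $c/n$-separated, this defines a bijection between the configurations.

The spacing within a row is $O(1/m)=o(n^{-1/2})$. Different rows are at least $cm/n\gg n^{-1/2}$ apart. The rows are therefore the components of the graph joining points at distance at most $n^{-1/2}$. Hence the bijection takes rows to rows of the same cardinality.

A closed geodesic not parallel to the rows takes every value of $x$, so it cannot stay near a row. Thus $\mathcal R_0$ preserves the direction of the rows, and
$$\mathcal R_0(x,y)=(\pm x+x_*,\ \pm y+y_*).$$

**The sequences agree.** Rows $0$ and $2$ are the largest and second largest, so each goes to the row with the same index. Since $K>4$, this is incompatible with reversing the cyclic order. So the first sign is $+$, and $N_j=N_j'$ for all $j$. Different sequences therefore give non-congruent surfaces.

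**There are no symmetries.** Now let $M=M'$. The map $(x,y)\mapsto(x,-y)$ does not preserve the period lattice, because $6Y/5\notin Y\mathbb Z$. So $\mathcal R_0$ is a translation. It preserves each row up to $O(n^{-3})$, so we may take $x_*=O(n^{-3})$.

Rows $1$ and $3$ show that both $my_*$ and $(m+1)y_*$ lie within $O(n^{-2})$ of $Y\mathbb Z$. Hence so does $y_*$. Since $T$ spans $\mathbb R^4$, every symmetry of $M$ is within $O(n^{-2})$ of the identity. A sufficiently small neighbourhood of the identity in $O(4)$ contains no nontrivial subgroup. The symmetry group of $M$ is therefore trivial. ∎

## References

- [CS] A. C.-P. Chu, D. Stern, *Minimal surface doublings and electrostatics for Schrödinger operators*, arXiv:2509.18630.
- [K] N. Kapouleas, *Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I*, J. Differential Geom. 106 (2017).
- [Ke] D. Ketover, *Flipping Heegaard splittings and minimal surfaces*, preprint (2022).
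- [KKMS1] M. Karpukhin, R. Kusner, P. McGrath, D. Stern, *Embedded minimal surfaces in $S^3$ and $B^3$ via equivariant eigenvalue optimization*, arXiv:2402.13121.
- [KKMS2] M. Karpukhin, R. Kusner, P. McGrath, D. Stern, *Nonorientable minimal surfaces embedded in the round 4-sphere*, arXiv:2608.23890.
- [KM1] N. Kapouleas, P. McGrath, *Generalizing the Linearized Doubling approach, I: General theory and new minimal surfaces and self-shrinkers*, arXiv:2001.04240.
- [KM2] N. Kapouleas, P. McGrath, *New minimal surface doublings of the Clifford torus and contributions to questions of Yau*, arXiv:2411.00613.
- [KMN] D. Ketover, F. C. Marques, A. Neves, *The catenoid estimate and its geometric applications*, J. Differential Geom. 115 (2020).
- [KY] N. Kapouleas, S.-D. Yang, *Minimal surfaces in the three-sphere by doubling the Clifford torus*, Amer. J. Math. 132 (2010), arXiv:math/0702565.
- [MM] A. Malchiodi, M. Montenegro, *Boundary concentration phenomena for a singularly perturbed elliptic problem*, Comm. Pure Appl. Math. 55 (2002).
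- [PSW] D. Platt, M. B. Schulz, A. Wood, *Free boundary minimal surfaces in the unit ball with trivial symmetry group*, arXiv:2611.36108.
- [W] D. Wiygul, *Minimal surfaces in the 3-sphere by stacking Clifford tori*, arXiv:1502.07420.
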